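\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}
\newcommand{\Loc}{\operatorname{Loc}^{\otimes}}
\newcommand{\suppC}{\supp^{\rm C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\unit}{\mathbf 1}
\newcommand{\bC}{\mathbf C}
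\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\sU}{\mathsf U}
\newcommand{\sR}{\mathsf R}
\newcommand{\ul}{\underline}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\res}{{\downarrow}}

\title[Noetherianity and stratification for finite tensor categories]
{Noetherianity and stratification for finite tensor categories in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stable category of every finite tensor category in characteristic zero has Noetherian Balmer spectrum, and that the localizing ideals of the big stable category are classified by the subsets of this spectrum. No braiding and no finiteness property of cohomology is assumed. We deduce that every faithful tensorial support datum on such a category classifies its thick ideals. In particular, under weak finite generation, the conjecture of Nakano--Vashaw--Yakimov that the spectrum is $\Proj$ of the categorical center follows from the tensor product property for compact objects alone. The main tool is a theory of Schur functors in braided categories, which we use to realize every prime ideal of a braided finite tensor category by a module of uniformly bounded dimension over a field extension.
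\end{abstract}

\maketitle

\section{Introduction}

The thick and the localizing tensor ideals of the stable module category of a finite group are classified by cohomological support \cite{BCR,BIK}. The same holds for finite group schemes \cite{FP,BIKP}. In the language of tensor-triangular geometry \cite{Ba1}, each of these results has a structural part, which says that the Balmer spectrum is Noetherian and stratifies the big category, and a computational part, which identifies the spectrum with $\Proj$ of the cohomology ring.

Noncommutative tensor-triangular geometry \cite{NVY1} aims at such results for all finite tensor categories, and in particular for all finite-dimensional Hopf algebras. Nakano, Vashaw and Yakimov conjectured that the spectrum of the stable category $\ul{\bC}$ of a finite tensor category $\bC$ is $\Proj C^\bullet$, where $C^\bullet$ is the categorical center of the cohomology ring \cite[Conjecture E]{NVY2}. Spectra have been determined for a number of families, see for instance \cite{NVY1,NVY2,NP,FN,Va,AAMM}, using finitely generated cohomology and the particular structure of the family. The general theory has been conditional. The criterion of \cite{NVY1} for computing the spectrum requires a support with a faithful and tensorial extension to big objects. Cai and Vashaw \cite{CV} constructed faithful extensions when the spectrum is Noetherian, and recorded its Noetherianity as an open question \cite[\S7]{CV}.

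In this paper we prove the structural part for all finite tensor categories in characteristic zero. We write $\Supp$ for the extended Balmer support of \cite{BF,CV}. Ideals are always two-sided.

\begin{theorem}[Theorems \ref{noeth}, \ref{strat} and \ref{descent}]\label{mainA}
Let $\bC$ be a finite tensor category over an algebraically closed field of characteristic zero, and let $G$ be the direct sum of its simple objects.
\begin{enumerate}
\item The space $\Spc\ul{\bC}$ is Noetherian. It is homeomorphic to a closed subspace of the spectrum of the stable category of the Drinfeld center of $\bC$.
\item The map $\Supp$ induces a bijection between the localizing ideals of $\ul{\Ind(\bC)}$ and the subsets of $\Spc\ul{\bC}$, and a bijection between the thick ideals of $\ul{\bC}$ and the specialization-closed subsets.
\item $\Supp(M\otimes G\otimes M')=\Supp(M)\cap\Supp(M')$ for all $M,M'\in\ul{\Ind(\bC)}$.
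\end{enumerate}
\end{theorem}

A stated goal of \cite{CV} is to find out how far the existence of a faithful tensorial extension follows from the other hypotheses in the criterion of \cite{NVY1}. For the categories above, it follows from them entirely.

\begin{theorem}[Theorems \ref{classifying} and \ref{central}]\label{mainB}
Let $\bC$ be as in Theorem \ref{mainA}.
\begin{enumerate}
\item If $(X,\sigma)$ is a faithful tensorial support datum on $\ul{\bC}$, then $\sigma(M)\subseteq\sigma(M')$ if and only if $M$ lies in the thick ideal generated by $M'$. If moreover $\sigma$ is realizing and $X$ is sober, then $X\cong\Spc\ul{\bC}$, and $\sigma$ has a faithful tensorial extension.
\item If $\bC$ satisfies weak finite generation and its central cohomological support is tensorial, then the comparison map $\Spc\ul{\bC}\to\Proj C^\bullet$ is a homeomorphism, and the localizing ideals of $\ul{\Ind(\bC)}$ are classified by the subsets of $\Proj C^\bullet$.
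\end{enumerate}
\end{theorem}

We do not prove finite generation of cohomology, nor tensoriality of the central cohomological support. Thus Conjecture E is reduced to these two statements about compact objects, but it is not settled here. Characteristic zero is essential to our method (Remark \ref{charp}).

Most of the work concerns braided categories. There we show that over each prime $\bP$ lies exactly one homological residue field in the sense of \cite{BKS,Ba2}, and that its unit object is simple. The uniqueness is Balmer's Nerves of Steel Conjecture for these categories; that conjecture is false in general \cite{BHR,Co}. We then find a field extension $\Omega$ and a module $E$ over it, of dimension bounded in terms of $\bC$ alone, such that
\[
\bP=\{M: M_\Omega\otimes E\text{ is projective}\}.
\]
These modules play the role of the $\pi$-points of \cite{FP}. They lie in a single variety of modules, so Noetherianity follows from the Hilbert basis theorem.

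Several ideas are borrowed. The use of vanishing Schur functors, and the comparison of $n!$ with an exponential, come from the theory of polynomial identities \cite{BR} and from Deligne \cite{De}; the latter device was applied to braids in \cite{EP}. The link between homological primes and nilpotence of consecutive maps in a triangle is due to Balmer \cite[Appendix A]{Ba3}. Section \ref{s-schur} uses the simplicial structure on pure braid groups \cite{BCWW} and Koszul duality for FI-modules \cite{CEF,SS}. The passage to field extensions is modeled on the generic points of \cite{BIKP}, and stratification by homological residue fields is studied in \cite{BHSZ}. The comparison of spectra with the Drinfeld center was begun in \cite{Va}.

Section \ref{s-background} contains background. In Section \ref{s-schur} we compare the Schur functors of $X$ and of $X/\unit$ in a braided category, and in Section \ref{s-residue} we apply this to homological residue fields. Sections \ref{s-noeth} and \ref{s-strat} prove Noetherianity and stratification in the braided case. Section \ref{s-center} removes the braiding, and Section \ref{s-appl} gives the applications to support varieties.

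\section{Finite tensor categories and support theories}\label{s-background}

Let $\kk$ be an algebraically closed field of characteristic zero and let $\bC$ be a finite tensor category over $\kk$ \cite{EO,EGNO}. We identify $\bC$ with the category of finite-dimensional modules over a finite-dimensional self-injective algebra $H$, and $\Ind(\bC)$ with the category of all modules. The tensor product has the form
\[
M\otimes N=T\otimes_{H\otimes H}(M\otimes_\kk N)
\]
for a finite-dimensional bimodule $T$ which is projective over $H\otimes H$. Hence
\begin{equation}\label{growth}
\dim X^{\otimes n}\le d(X)^n\quad(n\geq1),\qquad d(X):=\dim T\cdot\dim X .
\end{equation}
The same formula defines a tensor product of vector bundles with $H$-action on any $\kk$-scheme, and this product commutes with taking fibers. In particular, for a field $\Omega\supseteq\kk$, the finite-dimensional $H\otimes\Omega$-modules form a rigid monoidal category $\bC_\Omega$ with exact tensor product. It is braided if $\bC$ is, and its simple objects are obtained from those of $\bC$ by extension of scalars. We write $G$ for the sum of the simple objects over any field.

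Let $\bK_\Omega$ be the stable category of all $H\otimes\Omega$-modules. It is a rigidly-compactly generated monoidal triangulated category, and its compact part $\bK^c_\Omega=\ul{\bC_\Omega}$ is generated by $G$ as a thick subcategory \cite[Appendix A]{NVY2}. For $\Omega\subseteq\Omega'$ we denote extension of scalars by $M\mapsto M_{\Omega'}$ and its right adjoint, restriction of scalars, by $N\mapsto N\res$. Both functors preserve coproducts and detect zero objects, and
\begin{equation}\label{proj}
(M_{\Omega'}\otimes N)\res\cong M\otimes N\res .
\end{equation}

We write $\langle M\rangle$ and $\Loc(M)$ for the thick and the localizing ideal generated by $M$. A proper thick ideal $\bP$ is \emph{prime} if, whenever it contains the product of two thick ideals, it contains one of them. The primes form the space $\Spc\bK^c_\Omega$. Its closed sets are the intersections of the sets $\supp(M)=\{\bP:M\notin\bP\}$.

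In the braided case the results of \cite{Ba1} apply, as their proofs use only that $M\otimes N\cong N\otimes M$. Thus the spectrum is sober, $\supp(M\otimes N)=\supp(M)\cap\supp(N)$, and $\supp(M)\subseteq\supp(N)$ if and only if $M\in\langle N\rangle$. Moreover, a thick ideal which is disjoint from a multiplicative set is contained in a prime disjoint from that set \cite[Lemma 2.2]{Ba1}.

A \emph{support datum} $(X,\sigma)$ assigns to each compact object a closed subset of a $T_0$ space $X$, subject to the axioms in \cite[\S2]{CV}. These imply that $\sigma(M)\subseteq\sigma(M')$ for $M\in\langle M'\rangle$. The datum is \emph{faithful} if only the zero object has empty support, \emph{realizing} if every closed set is a support, and \emph{tensorial} if
\[
\textstyle\bigcup_{B\text{ compact}}\sigma(M\otimes B\otimes M')=\sigma(M)\cap\sigma(M').
\]
A tensorial datum has a unique continuous map $\eta$ from $X$ to the spectrum with $\sigma=\eta^{-1}\supp$. An \emph{extension} of $\sigma$ assigns subsets of $X$ to all objects, agrees with $\sigma$ on compact objects, obeys the same axioms, and sends coproducts to unions. It is \emph{faithful} if it detects zero, and \emph{tensorial} if the displayed formula holds whenever $M'$ is compact.

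When the spectrum is Noetherian, each specialization-closed subset $V$ gives a triangle of Rickard idempotents $\Gamma_V\unit\to\unit\to L_V\unit$. One puts
\[
\Gamma_\bP\unit=\Gamma_{\overline{\{\bP\}}}\unit\otimes L_{\{\bQ\,:\,\bP\notin\overline{\{\bQ\}}\}}\unit,\qquad
\Supp(M)=\{\bP:\Gamma_\bP\unit\otimes M\ne0\}.
\]

\begin{theorem}[{\cite[Theorem 1.4.1]{NVY1}, \cite[\S5]{CV}}]\label{recognition}
Let $(X,\sigma)$ be a faithful, tensorial and realizing support datum with $X$ Noetherian and sober. If $\sigma$ has a faithful tensorial extension $\widetilde\sigma$, then $\eta$ is a homeomorphism and $\widetilde\sigma=\eta^{-1}\Supp$.
\end{theorem}

\section{Schur functors in a braided category}\label{s-schur}

In Sections \ref{s-schur}--\ref{s-strat} the category $\bC$ is braided. In this section and the next, $\Omega\supseteq\kk$ is a fixed field.

Let $X\in\bC_\Omega$. For a partition $\lambda$ of $n$, we regard the Specht module $S^\lambda$ as a representation of the braid group $B_n$. Choose a finite-dimensional quotient of $\Omega B_n$ through which both the action on $X^{\otimes n}$ and the map to $\Omega S_n$ factor. In it, choose a primitive idempotent $e_\lambda$ with $e_\lambda S^\lambda\neq0$, and put
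\[
X_\lambda:=e_\lambda X^{\otimes n}.
\]
Any two such idempotents are conjugate, and they remain of this kind in smaller such quotients and after extension of scalars. So $X_\lambda$ is well defined up to isomorphism, and its formation commutes with field extensions.

\begin{lemma}\label{hook}
Let $q>6\,d(X)$. If $X_\lambda\ne0$ in $\bC_\Omega$, then $\lambda_q<q$.
\end{lemma}

\begin{proof}
Suppose that $\lambda$ contains the square $\nu=(q^q)$, and put $m=q^2$. As $S^\lambda$ is a composition factor of the $B_n$-module $X^{\otimes n}$, the module $S^\nu$ is a composition factor of its restriction to $B_m$. The annihilator of $X^{\otimes m}$ in $\Omega B_m$ kills $X^{\otimes n}$, so $S^\nu$ is also a composition factor of $X^{\otimes m}$. The hook length formula and \eqref{growth} give $(q/6)^m\le m!/(2q)^m\le\dim S^\nu\le d(X)^m$, a contradiction.
\end{proof}

For the rest of the section we fix an exact sequence in $\bC_\Omega$ and its connecting morphism in $\bK_\Omega$:
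\begin{equation}\label{ses}
0\to\unit\xrightarrow{\ \beta\ }X\to C\to0,\qquad\partial:C\to\Sigma\unit.
\end{equation}
For $J\subseteq[n]=\{1,\dots,n\}$, let $\iota_J:X^{\otimes|J|}\to X^{\otimes n}$ be the monomorphism which inserts $\beta$ in the positions outside $J$. For $\sigma\in S_n$, let $\sigma_J\in S_{|J|}$ be the permutation given by the bijection of ordered sets $J\to\sigma(J)$. Let $A_n^\sigma\subseteq\End(X^{\otimes n})$ be the span of the braids with underlying permutation $\sigma$.

The external direct sum $A_n=\bigoplus_\sigma A^\sigma_n$ is a quotient algebra of $\Omega B_n$. By naturality of the braiding, deleting the strands which start outside $J$ gives linear maps $d_J:A_n^\sigma\to A_{|J|}^{\sigma_J}$, characterized by
\[
a\,\iota_J=\iota_{\sigma(J)}\,d_J(a).
\]
Put $\epsilon=d_\varnothing$. The map $\Omega B_n\to\Omega S_n$ factors through $A_n$, sending $a\in A_n^\sigma$ to $\epsilon(a)\sigma$. The next result replaces the braid groups by symmetric groups, compatibly with $\beta$.

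\begin{proposition}\label{rectify}
There are elements $s_n(\sigma)\in A_n^\sigma$ for $n\ge0$ and $\sigma\in S_n$, with $s_0(1)=1$, such that
\begin{enumerate}
\item $s_n(\sigma)s_n(\tau)=s_n(\sigma\tau)$;
\item $d_Js_n(\sigma)=s_{|J|}(\sigma_J)$ for all $J\subseteq[n]$;
\item the idempotent $e_n:=s_n(1)$ is primitive in $A^1_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $s_m$ has been constructed for $m<n$. We first find, for each $\sigma$, an element $a_\sigma\in A_n^\sigma$ which satisfies (2) for all proper subsets $J$.

Write $d_i$ for deletion of the strand labelled $i$, keeping the labels of the other strands. After multiplying by the inverse of a braid lying over $\sigma$, the problem becomes the following. We are given $b_1,\dots,b_n\in A^1_{n-1}$ with $d_jb_i=d_ib_j$, and we want $a\in A_n^1$ with $d_ia=b_i$ for all $i$. Let $d^i$ add to a pure braid a strand labelled $i$ which passes in front of all the others. Then $d^i(b)$ is the conjugate of $b\otimes\mathrm{id}_X$ by a fixed braid, so $d^i$ induces a linear map $A^1_{n-1}\to A^1_n$. We have $d_id^i=\mathrm{id}$, and $d_jd^i=d^id_j$ for $j\ne i$. Start with $a=0$, and for $i=1,\dots,n$ in turn replace $a$ by $a+d^i(b_i-d_ia)$. The $i$th step achieves $d_ia=b_i$. It does not change $d_ja$ for $j<i$, because $d_j(b_i-d_ia)=d_jb_i-d_ib_j=0$. This produces $a_\sigma$.

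Let $\mf j\subseteq A_n$ be the graded ideal whose homogeneous elements are those killed by $d_J$ for all proper $J$, and denote classes modulo $\mf j$ by a bar. By induction, $\bar a_\sigma\bar a_\tau=\bar a_{\sigma\tau}$. The algebra $\bar a_1\bar A_n^1\bar a_1$ embeds in the product of the local algebras $e_{|J|}A^1_{|J|}e_{|J|}$, compatibly with $\epsilon$. So the kernel of $\epsilon$ on it is nilpotent, and $\bar a_1$ is primitive. Lift $\bar a_1$ to a primitive idempotent $e\in A_n^1$. Then $\mf r=e\mf je\cap A_n^1$ is a proper ideal of the local algebra $eA^1_ne$, hence nilpotent. The set
\[
\textstyle\bigsqcup_\sigma\{g\in eA_n^\sigma e:\bar g=\bar a_\sigma\}
\]
is therefore a group, and it is an extension of $S_n$ by $e+\mf r$. The normal subgroups $e+\mf r^i$ form a finite series whose factors are $\mathbb Q$-vector spaces. Since $H^2(S_n,-)$ vanishes on such modules, the extension splits. Let $s_n$ be a splitting.
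\end{proof}

Put $X_n=e_nX^{\otimes n}$ and $C_n=e_nC^{\otimes n}$; the group $S_n$ acts on both through $s_n$. By (3), the surjection $e_nA_ne_n\to\Omega S_n$ has nilpotent kernel. As $s_n$ is a section of it, $s_n$ carries primitive idempotents of $\Omega S_n$ to primitive idempotents of $A_n$. Hence
\begin{equation}\label{isotypic}
\textstyle X_n\cong\bigoplus_{|\lambda|=n}S^\lambda\otimes_\Omega X_\lambda,\qquad C_n\cong\bigoplus_{|\lambda|=n}S^\lambda\otimes_\Omega C_\lambda .
\end{equation}
Filter $X^{\otimes n}$ by the subobjects $\mc F^j=\sum_{|J|=n-j}\operatorname{im}\iota_J$. The $j$th graded piece is $\bigoplus_{|J|=n-j}C^{\otimes(n-j)}$. The idempotent $e_n$ preserves the filtration, and by (2) it acts on each of these summands as $e_{n-j}$. Thus
\begin{equation}\label{graded}
\mc F^jX_n/\mc F^{j+1}X_n\cong\operatorname{Ind}_{S_{n-j}\times S_j}^{S_n}C_{n-j},
\end{equation}
where $S_j$ acts trivially.

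\begin{lemma}\label{koszul}
Let $R$ be a dg module over a polynomial ring $\Omega[x_1,\dots,x_q]$ with zero differential, and suppose that $R$ is free as a module. If each $x_i^N$ annihilates $H^*(R)$, then $H^*(R)\to H^*(R/(x_1^M,\dots,x_q^M)R)$ is injective for $M=2^qN$.
\end{lemma}

\begin{proof}
Put $R_i=R/(x_1^M,\dots,x_i^M)R$. There are exact sequences
\[
0\to R_{i-1}\xrightarrow{x_i^M}R_{i-1}\to R_i\to0.
\]
By induction, every $x_j^{2^iN}$ annihilates $H^*(R_i)$. Hence each map $H^*(R_{i-1})\to H^*(R_i)$ is injective.
\end{proof}

\begin{notation}
For a nonzero object $W\in\bK_\Omega$, put $h_W(M)=\Hom^*_{\bK_\Omega}(G,M\otimes W)$. This vanishes if and only if $M\otimes W=0$. Set
\[
\Lambda_W(X)=\{\lambda:h_W(X_\lambda)\ne0\}.
\]
This set contains the empty partition. Let $r_W(X)$ be the number of indices $i$ for which $\lambda_i$ is unbounded on $\Lambda_W(X)$. It is finite by Lemma \ref{hook}.
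\end{notation}

\begin{theorem}\label{rows}
Consider the sequence \eqref{ses}, a nonzero $W\in\bK_\Omega$, and $N\geq1$.
\begin{enumerate}
\item If $h_W(X^{\otimes n}\otimes\beta^{\otimes N})=0$ for all $n$, then $r_W(X)\le r_W(C)$.
\item Suppose that $\partial^{\otimes N}\otimes W=0$. Then for each $\mu\in\Lambda_W(C)$ and each $b\ge\mu_1$, some $\lambda\in\Lambda_W(X)$ contains the partition $(b,\mu_1,\mu_2,\dots)$. In particular, $r_W(X)>r_W(C)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $P_\bullet$ be a complete projective resolution of $G$, and put $\Phi(M)=\Hom(P_\bullet,M\otimes W)$. Then $\Phi$ is an exact functor from $\bC_\Omega$ to complexes of vector spaces, and $H^*\Phi=h_W$. For a finite-dimensional super vector space $U$, define complexes
\[
\textstyle V=\bigoplus_n\Phi(X_n)\otimes_{S_n}U^{\otimes n},\qquad \bar V=\bigoplus_n\Phi(C_n)\otimes_{S_n}U^{\otimes n}.
\]
Let $u\in U$ act on $V$ by $v\otimes w\mapsto\Phi(\iota_{[n]})(v)\otimes w\otimes u$, where $\iota_{[n]}:X_n\to X_{n+1}$. By Proposition \ref{rectify}(2), this makes $V$ a complex of modules over the supercommutative algebra $\Sym(U)$. Let $\mf m$ be the augmentation ideal. By \eqref{graded},
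\[
\mf m^jV/\mf m^{j+1}V\cong\bar V\otimes\Sym^j(U).
\]
So $V$ is free as a $\Sym(U)$-module, and $V/\mf mV=\bar V$.

(1) Take $U$ of dimension $(q|q)$, with $q$ as in Lemma \ref{hook}, and let $x_1,\dots,x_q$ be a basis of its even part. The hypothesis implies that each $x_i^N$ annihilates $H^*(V)$. The ideal $(x_1^M,\dots,x_q^M)$ contains some power $\mf m^j$, so $H^*(V)\to H^*(V/\mf m^jV)$ is injective by Lemma \ref{koszul}. This map is obtained by applying $-\otimes_{S_n}U^{\otimes n}$ to the maps
\begin{equation}\label{inj}
h_W(X_n)\to h_W(X_n/\mc F^jX_n).
\end{equation}
We have $S^\lambda\otimes_{S_n}U^{\otimes n}\neq0$ whenever $\lambda_{q+1}\le q$ \cite{BR}. By \eqref{isotypic} and Lemma \ref{hook}, this covers every constituent of $h_W(X_n)$. Hence \eqref{inj} is injective for all $n$. By \eqref{graded} and Pieri's rule, each $\lambda\in\Lambda_W(X)$ is obtained from some $\mu\in\Lambda_W(C)$ by adding fewer than $j$ boxes. This proves (1).

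(2) Take $U$ purely odd, with underlying space $L$ of dimension $b$, so that $\Sym(U)=\bigwedge L$. Let $y_1,\dots,y_b$ be a basis of $L$, with dual basis $\xi_1,\dots,\xi_b$, and put $\omega=y_1\cdots y_b$. Write $L_\nu$ for the irreducible $GL(L)$-module of highest weight $\nu$, and $\lambda'$ for the transpose of $\lambda$. By \eqref{isotypic}, the irreducible constituents of $H^*(V)$ are the $L_{\lambda'}$ with $\lambda\in\Lambda_W(X)$ and $\lambda_1\le b$. The same holds for $H^*(\bar V)$ and $\Lambda_W(C)$.

Since $V$ is free over $\bigwedge L$, the Koszul complex
\[
0\to\omega V\to V\to V\otimes L^*\to V\otimes\Sym^2(L^*)\to\cdots,
\]
with differential $\sum y_i\xi_i$, is exact. Let $R=V\otimes\Sym(L^*)$ be the direct sum total complex. The rows above are exact and bounded on the left, so $\omega V\to R$ is a quasi-isomorphism. Therefore
\[
H^*(R)\cong H^*(\bar V)\otimes\det L .
\]

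We claim that each $\xi_i^N$ annihilates $H^*(R)$. Let $v\in V$ lift a cocycle $\bar v\in\bar V$, and write $dv=\sum_iy_iv_i$. The total differential of $(\prod_{j\neq i}y_j)v$ is $\pm\omega v_i\pm\xi_i\omega v$. So, up to sign, $\xi_i$ acts on $H^*(\bar V)$ by $[\bar v]\mapsto[\bar v_i]$. This is a component of the connecting map of
\[
0\to\bar V\otimes U\to V/\mf m^2V\to\bar V\to0.
\]
That sequence is obtained, by applying $e_n$, $\Phi$ and $-\otimes_{S_n}U^{\otimes n}$, from
\[
\textstyle0\to\bigoplus_{l=1}^nC^{\otimes(n-1)}\to X^{\otimes n}/\mc F^2\to C^{\otimes n}\to0 .
\]
The $l$th component of the connecting morphism of this last sequence is $\partial$ applied in position $l$. Thus $\xi_i^N$ acts by a sum of maps, each induced by applying $\partial$ in $N$ positions of $C^{\otimes n}$. By means of the braiding, each such morphism is isomorphic to $C^{\otimes(n-N)}\otimes\partial^{\otimes N}$, so $h_W$ kills it. This proves the claim.

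By Lemma \ref{koszul}, $H^*(R)$ embeds equivariantly in $H^*(R/(\xi_1,\dots,\xi_b)^jR)$ for large $j$. The latter complex has a finite filtration with factors $V\otimes\Sym^i(L^*)$. So there are $\lambda\in\Lambda_W(X)$ and $i\geq0$ such that $L_{\mu'}\otimes\det L$ occurs in $L_{\lambda'}\otimes\Sym^i(L^*)$. Equivalently, $L_{\lambda'}$ occurs in $L_{\mu'+(1^b)}\otimes\Sym^i(L)$. By Pieri's rule $\lambda'$ contains $\mu'+(1^b)$, which is the transpose of $(b,\mu_1,\mu_2,\dots)$.
\end{proof}

\section{Homological residue fields}\label{s-residue}

We recall the construction of \cite{BKS,Ba2}. It is written there for symmetric categories, but the proofs of the facts below use only a braiding. Let $\mc A$ be the Grothendieck category of additive presheaves on $\bK^c_\Omega$, with the Day tensor product. A \emph{homological prime} is a maximal proper Serre tensor ideal $\mc B$ in the category of finitely presented objects of $\mc A$. Let $\bar{\mc A}$ be the quotient of $\mc A$ by the localizing subcategory generated by $\mc B$, and let $F:\bK_\Omega\to\bar{\mc A}$ be induced by the restricted Yoneda functor.

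\begin{enumerate}
\item[(F1)] The functor $F$ is homological and braided monoidal. Each $FM$ is flat, and is the colimit of the $FX$ over the finite-dimensional submodules $X\subseteq M$.
\item[(F2)] The category $\bar{\mc A}$ is locally coherent. For compact $X$, the object $FX$ is finitely presented, and its finitely generated subobjects are the images of the maps $Fa$ for $a:Y\to X$ in $\bK^c_\Omega$. The morphisms of $\bK^c_\Omega$ killed by $F$ determine $\mc B$.
\item[(F3)] Every nonzero Serre tensor ideal of finitely presented objects of $\bar{\mc A}$ contains $\unit$.
\item[(F4)] Let $u:\unit\to I$ be an injective hull in $\bar{\mc A}$. There is $E\in\bK_\Omega$ with $FE=I$ such that $F$ gives bijections $\Hom(M,E)\cong\Hom(FM,I)$ for all $M$.
\item[(F5)] The compact objects killed by $F$ form a prime $\bP$. Every prime arises in this way \cite[Corollary 3.9]{Ba2}.
\end{enumerate}
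By (F4) and duality, $F$ is injective on morphisms into $Y\otimes E$ for compact $Y$. Also $FY\otimes u$ is a monomorphism. Hence, for a morphism $f$ of $\bK^c_\Omega$,
\begin{equation}\label{vanish}
Ff=0\iff f\otimes E=0 .
\end{equation}
In particular $\Lambda_E(X)=\{\lambda:X_\lambda\notin\bP\}$ depends only on $\bP$. We denote this set by $\Lambda_\bP(X)$, and write $r_\bP(X)$ for $r_E(X)$.

\begin{theorem}\label{simple}
The unit of $\bar{\mc A}$ is simple. For every sequence \eqref{ses}, exactly one of $F\beta$ and $F\partial$ is zero, and
\[
F\beta=0\iff r_\bP(X)\le r_\bP(C).
\]
There is exactly one homological prime over each $\bP\in\Spc\bK^c_\Omega$.
\end{theorem}

\begin{proof}
For $f$ in $\bK^c_\Omega$, consider the finitely presented objects $D$ such that $Ff^{\otimes N}\otimes D=0$ for some $N$. By flatness they form a Serre tensor ideal, as in \cite{BKS}. So by (F3), if $Ff\otimes D=0$ for some finitely presented $D\ne0$, then $Ff^{\otimes N}=0$ for some $N$.

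Suppose that $\unit$ is not simple. Then it has a finitely generated subobject $D\neq0,\unit$. Every morphism $\unit\to X$ in $\bK_\Omega^c$ is represented by a monomorphism, after adding a projective summand to $X$. So by (F2) there is a sequence \eqref{ses} with
\[
D=\ker F\beta=\operatorname{im}F(\Sigma^{-1}\partial).
\]
The map $F\beta\otimes D$ is zero, since its composite with the monomorphism $FX\otimes D\to FX$ is zero. The map $F(\Sigma^{-1}\partial)\otimes(\unit/D)$ is zero, since its composite with the epimorphism from $F\Sigma^{-1}C$ is zero. Hence $F\beta^{\otimes N}$ and $F\partial^{\otimes N}$ both vanish for large $N$. By \eqref{vanish}, both parts of Theorem \ref{rows} apply with $W=E$, and they contradict each other.

So $\unit$ is simple. By exactness, precisely one of $F\beta$ and $F\partial$ is zero, and Theorem \ref{rows} gives the stated criterion. By duality, every morphism of $\bK^c_\Omega$ corresponds to one with source $\unit$, and $F$ kills both or neither. Thus $\bP$ determines the morphisms killed by $F$, and hence $\mc B$.
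\end{proof}

\begin{remark}\label{charp}
The first assertion fails in positive characteristic. For the cyclic group of odd prime order $p$, take the nonsplit self-extension of the trivial module. In the stable category, both $\beta$ and $\partial$ are tensor-nilpotent.
\end{remark}

\begin{definition}
A \emph{point} is a pair $(\Omega,\bP)$ with $\bP\in\Spc\bK^c_\Omega$. We write $F_\bP$ and $E_\bP$ for the associated $F$ and $E$, and put $\kappa(\bP)=\End_{\bar{\mc A}}(\unit)$. This ring is commutative, so by Theorem \ref{simple} it is a field extension of $\Omega$. The point is \emph{rational} if $\kappa(\bP)=\Omega$. A point $(\Omega',\bQ)$ \emph{lies over} $(\Omega,\bP)$ if $\Omega\subseteq\Omega'$ and $\bP=\{M:M_{\Omega'}\in\bQ\}$.
\end{definition}

\begin{lemma}\label{basechange}
Let $(\Omega',\bQ)$ lie over $(\Omega,\bP)$. For a morphism $f$ of $\bK^c_\Omega$, we have $F_\bP f=0$ if and only if $F_\bQ f_{\Omega'}=0$. For $M\in\bK_\Omega$, we have $F_\bP M=0$ if and only if $F_\bQ M_{\Omega'}=0$.
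\end{lemma}

\begin{proof}
We have $\Lambda_\bQ(X_{\Omega'})=\Lambda_\bP(X)$ for all $X$, so the first claim follows from Theorem \ref{simple} and duality. By (F1) and (F2), $F_\bP M=0$ if and only if each finite-dimensional $X\subseteq M$ lies in a finite-dimensional $X'\subseteq M$ such that $F_\bP$ kills the inclusion $X\to X'$. The submodules $X_{\Omega'}$ are cofinal in $M_{\Omega'}$, so the second claim follows from the first.
\end{proof}

\begin{lemma}\label{retract}
For $M\in\bK_\Omega$ the following are equivalent:
\begin{enumerate}
\item $F_\bP M\neq0$;
\item $E_\bP$ is a direct summand of $M\otimes Y\otimes E_\bP$ for some compact $Y$;
\item $M\otimes E_\bP\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (1). There is a compact $X$ and a map $X\to M$ which is not killed by $F$. Its mate $g:\unit\to M\otimes X^*$ is not killed either, so $Fg$ is a monomorphism by Theorem \ref{simple}. Since $I$ is flat and injective, $Fg\otimes I$ is a split monomorphism. By (F4), so is $g\otimes E$. This gives (2), which clearly implies (3).

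Finally, suppose that $FM=0$. By the description in the previous proof and \eqref{vanish}, $h_E(M)=\varinjlim_Xh_E(X)=0$. So $M\otimes E=0$.
\end{proof}

\begin{proposition}\label{bounded}
Put $b_0=3\,d(G)^2\dim H$. If $(\Omega,\bP)$ is rational, then $E_\bP$ is isomorphic in $\bK_\Omega$ to a module of dimension at most $b_0$ over $\Omega$.
\end{proposition}

\begin{proof}
Let $\mc H\subseteq\Hom(FG,I)$ be a subspace of finite dimension $r>0$. The image of the resulting map $FG\to I^r$ is nonzero, so it contains a copy of the simple object $\unit$. By (F2) there is a map $a_1:Y_1\to G$ in $\bK^c_\Omega$ such that this copy is the image of $FY_1\to I^r$. Let $\pi_1:FY_1\to\unit$ be the resulting epimorphism. By rationality $\Hom(\unit,I)=\Omega u$. So there is a nonzero linear form $\phi$ on $\mc H$ with $f\circ Fa_1=\phi(f)\,u\pi_1$ for all $f\in\mc H$.

Choose $f_1$ with $\phi(f_1)=1$, and repeat the construction with $\ker\phi$ in place of $\mc H$. We obtain $a_1,\dots,a_r$, maps $f_1,\dots,f_r$ and epimorphisms $\pi_i$ such that
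\[
f_i\circ Fa_i=u\pi_i,\qquad f_j\circ Fa_i=0\quad\text{for }j>i.
\]
For each $\sigma\in S_r$, let $g_\sigma\in\End(G^{\otimes r})$ be the action of a braid lying over $\sigma$. For $\tau\in S_r$, consider the composite
\[
(f_{\tau^{-1}(1)}\otimes\dots\otimes f_{\tau^{-1}(r)})\circ Fg_\sigma\circ F(a_1\otimes\dots\otimes a_r).
\]
By naturality of the braiding, it equals $\bigotimes_i(f_{\tau^{-1}\sigma(i)}\circ Fa_i)$ followed by an isomorphism. So it is zero unless $\sigma=\tau$. For $\sigma=\tau$ it is nonzero, because $\bigotimes\pi_i$ is an epimorphism onto $\unit$ and $u^{\otimes r}$ is a monomorphism. The $g_\sigma$ are therefore linearly independent. By \eqref{growth}, $r!\le d(G)^{2r}$, and so $r\le3\,d(G)^2$.

By (F4), $\dim\Hom_{\bK_\Omega}(G,E)\le3\,d(G)^2$. Represent $E$ by a module with no nonzero projective summand. Then no nonzero map from a simple module to $E$ factors through a projective, so the socle of $E$ has length at most $3\,d(G)^2$. Since $E$ embeds in the injective hull of its socle, $\dim E\le b_0$.
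\end{proof}

\section{Noetherianity of the Balmer spectrum}\label{s-noeth}

We now show that a rational point lies over every point.

\begin{lemma}\label{lift}
Let $(\Omega,\bP)$ be a point, let $\Omega'\supseteq\Omega$, and let $Y\in\bK^c_{\Omega'}$ satisfy $Y\otimes(E_\bP)_{\Omega'}\ne0$. Then there is a point $(\Omega',\bQ)$ over $(\Omega,\bP)$ with $Y\notin\bQ$. In particular, $\Spc\bK^c_{\Omega'}\to\Spc\bK^c_\Omega$ is surjective.
\end{lemma}

\begin{proof}
The compact objects annihilated by $(E_\bP)_{\Omega'}$ form a thick ideal which contains the image of $\bP$. By rigidity, $Y\in\langle Y^{\otimes n}\rangle$ for all $n$. Together with Lemma \ref{retract}(2), this shows that the ideal is disjoint from the multiplicative set $\{Y^{\otimes n}\otimes Z_{\Omega'}:n\geq0,\ Z\notin\bP\}$. Let $\bQ$ be a prime which contains the ideal and avoids the set. For the last claim take $Y=\unit$.
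\end{proof}

The next proposition provides a substitute for the Koszul object of $x-s$, where $x\in\kappa(\bP)$ and $s$ is an indeterminate. It does not require $x$ to come from cohomology.

\begin{proposition}\label{pencil}
Let $(\Omega,\bP)$ be a point which is not rational, with $\Omega$ algebraically closed. There are morphisms $\beta,\gamma:\unit\to X$ in $\bC_\Omega$, and a vector bundle $\mc Y$ with $H$-action on $\mathbb P^1_\Omega$ with generic fiber $\mc Y_s\in\bC_{\Omega(s)}$, such that:
\begin{enumerate}
\item $F_\bP(\gamma-a\beta)\ne0$ for all $a\in\Omega$, and all closed fibers of $\mc Y$ lie in $\bP$;
\item $\mc Y_s\otimes(E_\bP)_{\Omega(s)}\neq0$;
\item $F_\bQ(\gamma-s\beta)=0$ for some point $(\Omega(s),\bQ)$ over $(\Omega,\bP)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $x\in\kappa(\bP)\setminus\Omega$; it is transcendental over $\Omega$. By (F4), the maps $u$ and $xu$ come from maps $\unit\to E$. These factor through maps $\beta,\gamma:\unit\to X$, where $X\subseteq E$ is finite-dimensional. Since $\unit$ is finitely presented in $\bar{\mc A}$, we can enlarge $X$ so that
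\[
F\gamma=xF\beta,\qquad F\beta\neq0 .
\]
No nontrivial $\Omega$-linear combination of $\beta$ and $\gamma$ is killed by $F$. Identify $\mathbb P^1$ with the space of lines in their span. The tautological map $\unit\otimes\mc O(-1)\to X\otimes\mc O$ is injective on every fiber, so its cokernel $\mc C$ is a vector bundle. The generic fiber $\mc C_s$ is the cokernel of $\gamma-s\beta$.

Put $m=r_\bP(X)$. Then $m\ge1$ by Theorem \ref{simple}. Let $\ell$ be the maximum of $\lambda_{m+1}$ on $\Lambda_\bP(X)$. Theorems \ref{simple} and \ref{rows}(2) give the following statement.
\begin{enumerate}
\item[$(*)$] Let $(\Omega',\bQ)$ lie over $(\Omega,\bP)$, and let $C$ be the cokernel of a map $\unit\to X_{\Omega'}$ which is not killed by $F_\bQ$. Then $\mu_m\le\ell$ for all $\mu\in\Lambda_\bQ(C)$.
\end{enumerate}

By (F4), the field $\kappa(\bP)$ acts on $E$ in $\bK_\Omega$. We have $\gamma\otimes E=\beta\otimes x$, because $F$ is injective on maps into $X\otimes E$. Let $W$ be the cone of the endomorphism $x-s$ of $E_{\Omega(s)}$. For $M\in\bC_\Omega$, the space $h_E(M)\otimes_\Omega\Omega(s)$ is a free module over $\kappa(\bP)\otimes_\Omega\Omega(s)$. This ring is a localization of $\kappa(\bP)[s]$. As $x$ is transcendental, its quotient by the nonzerodivisor $x-s$ is $\kappa(\bP)$. So there is a natural isomorphism
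\[
h_W(M_{\Omega(s)})\cong h_E(M)
\]
under which $s$ acts as $x$. It follows that $W\neq0$, that $r_W(X_{\Omega(s)})=m$, and that $h_W$ kills $X^{\otimes n}\otimes(\gamma-s\beta)$ for all $n$. By Theorem \ref{rows}(1), there is $\mu\in\Lambda_W(\mc C_s)$ with $\mu_m>\ell$.

Let $n=|\mu|$. The bundle $\mc C^{\otimes n}$ is a $B_n$-equivariant quotient of $X^{\otimes n}\otimes\mc O$. So the idempotent $e_\mu$ chosen for $X$ acts on it. Put $\mc Y=e_\mu\mc C^{\otimes n}$. Its fiber at any point $a$ is $(\mc C_a)_\mu$. The closed fibers lie in $\bP$ by $(*)$, which proves (1). By the choice of $\mu$ we have $\mc Y_s\otimes W\ne0$, which implies (2). Lemma \ref{lift} now gives a point $(\Omega(s),\bQ)$ over $(\Omega,\bP)$ with $\mu\in\Lambda_\bQ(\mc C_s)$. By $(*)$ it satisfies (3).
\end{proof}

\begin{corollary}\label{rational}
Over every point there lies a rational point.
\end{corollary}

\begin{proof}
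Say that a pair $\beta,\gamma:\unit\to X$ is \emph{solved} at a point $(\Omega',\bQ)$ if $F_\bQ(\gamma-a\beta)=0$ for some $a\in\Omega'$. By Lemma \ref{basechange}, the pair is then solved at all points lying over that one. A chain of points has a union, which is again a point, because any finite collection of compact objects and morphisms over the union of the fields is defined over one of them.

Given $(\Omega_i,\bP_i)$, well-order the isomorphism classes of pairs in $\bC_{\Omega_i}$ and treat them in turn. If the pair at hand is solved at some point lying over the current one, pass to such a point. Take unions at limit stages. At the end, pass to an algebraic closure by Lemma \ref{lift}, and call the result $(\Omega_{i+1},\bP_{i+1})$.

Start from the given point, and let $(\Omega_\infty,\bP_\infty)$ be the union over $i\in\mathbb N$. The field $\Omega_\infty$ is algebraically closed. Any pair in $\bC_{\Omega_\infty}$ is defined over some $\Omega_i$. So if it is solved at a point over $(\Omega_\infty,\bP_\infty)$, it is solved at $(\Omega_\infty,\bP_\infty)$ itself. By Proposition \ref{pencil}(1) and (3), this point must be rational.
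\end{proof}

Let $\mc X_\Omega$ be the disjoint union, over $d\le b_0$, of the schemes of $H\otimes\Omega$-module structures on $\Omega^d$. It has finite type over $\Omega$. Each $z\in\mc X_\Omega$ defines a module $N_z$ over its residue field $\Omega(z)$. For $M\in\bC_\Omega$ put
\[
\mc V(M)=\{z\in\mc X_\Omega:M_{\Omega(z)}\otimes N_z\text{ is not projective}\}.
\]
This set is closed, by upper semicontinuity of $\dim\Ext^1(G,-)$.

\begin{theorem}\label{noeth}
For $M,M'\in\bK^c_\Omega$, we have $\supp(M)\subseteq\supp(M')$ if and only if $\mc V(M)\subseteq\mc V(M')$. The space $\Spc\bK^c_\Omega$ is Noetherian, and each of its closed subsets is the support of an object.
\end{theorem}

\begin{proof}
If $\supp(M)\subseteq\supp(M')$, then $M\in\langle M'\rangle$, and so $\mc V(M)\subseteq\mc V(M')$. Conversely, let $\bP\in\supp(M)\setminus\supp(M')$, and choose a rational point $(\Omega',\bQ)$ over it. By Proposition \ref{bounded}, $E_\bQ$ is obtained from some $N_z$ by extension of scalars. By \eqref{vanish}, $z\in\mc V(M)\setminus\mc V(M')$.

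Since $\mc X_\Omega$ is Noetherian, the supports of objects satisfy the descending chain condition. They are closed under finite intersections, and every closed set is an intersection of them. So every closed set is a support, and the spectrum is Noetherian.
\end{proof}

\section{Stratification in the braided case}\label{s-strat}

Let $\bL_\Omega\subseteq\bK_\Omega$ be the localizing ideal generated by the objects $E_\bQ\res$, where $(\Omega',\bQ)$ runs over the rational points with $\Omega'\supseteq\Omega$. For any $N\in\bK_{\Omega'}$, the ideal $\Loc(N)$ is the localizing subcategory generated by $G\otimes N$. So \eqref{proj} gives
\begin{equation}\label{resloc}
\Loc(N)\res\subseteq\Loc(N\res),\qquad \bL_{\Omega'}\res\subseteq\bL_\Omega .
\end{equation}

\begin{proposition}\label{generate}
We have $\bL_\Omega=\bK_\Omega$ for every $\Omega$.
\end{proposition}

\begin{proof}
Call $(\Omega,M)$ \emph{bad} if $M\in\bK_\Omega^c$ and $M\notin\bL_\Omega$. We must show that there is no bad pair. Say that $(\Omega',M')$ is \emph{smaller} than $(\Omega,M)$ if $\Omega'\supseteq\Omega$ and $\supp(M')\subsetneq\supp(M_{\Omega'})$. By Lemma \ref{lift}, strict inclusions of supports persist under field extension. So an infinite descending sequence of pairs would contradict Theorem \ref{noeth} over the union of the fields.

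Suppose, then, that $(\Omega,M)$ is a bad pair with no smaller bad pair. The restriction of $M_{\bar\Omega}$ is a direct sum of copies of $M$, so by \eqref{resloc} we may assume that $\Omega$ is algebraically closed. The set $\supp(M)$ is nonempty. It is irreducible, since otherwise $M\in\langle M_1\oplus M_2\rangle$ with $M_1$ and $M_2$ of smaller support. Let $\bP$ be its generic point. For a contradiction it suffices to find a compact $M'\in\bL_\Omega$ with $M'\notin\bP$, because then $M\in\langle M'\rangle$.

If $(\Omega,\bP)$ is rational, take $M'=E_\bP$, which is compact by Proposition \ref{bounded}. Otherwise, let $\mc Y$ be as in Proposition \ref{pencil}. Put $\mc M=\mc Y\otimes M\otimes\mc O(j)$, with $j$ so large that $H^1(\mathbb P^1,\mc M)=0$. Each closed fiber $\mc M_a$ lies in $\bP\cap\langle M\rangle$. It therefore has smaller support than $M$, and so $\mc M_a\in\bL_\Omega$.

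Next we treat the generic fiber $\mc M_s$. Choose a rational point $(\Omega',\bQ)$ over $(\Omega,\bP)$. The vector bundle $\mc Y\otimes E_\bQ$ on $\mathbb P^1_{\Omega'}$ has projective fibers at the points of $\mathbb P^1(\Omega)$, so its generic fiber is projective. Thus $(E_\bQ)_{\Omega'(s)}$ annihilates $(\mc M_s)_{\Omega'(s)}$, while it does not annihilate $M_{\Omega'(s)}$. Hence $M_{\Omega(s)}\notin\langle\mc M_s\rangle$, and $(\Omega(s),\mc M_s)$ is smaller than $(\Omega,M)$. By \eqref{resloc}, $\mc M_s\res\in\bL_\Omega$.

Let $M'=H^0(\mathbb P^1,\mc M)$, which is finite-dimensional. Taking principal parts gives an exact sequence of $H\otimes\Omega$-modules
\[
\textstyle0\to M'\to\mc M_s\res\to\bigoplus_{a\in\mathbb P^1(\Omega)}D_a\to0 .
\]
The order of the pole defines an exhaustive increasing filtration of $D_a$ whose factors are isomorphic to $\mc M_a$. So $D_a$ lies in $\bL_\Omega$ and is annihilated by $E_\bP$. It follows that $M'\in\bL_\Omega$, and that
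\[
M'\otimes E_\bP\cong\bigl(\mc Y_s\otimes(M\otimes E_\bP)_{\Omega(s)}\bigr)\res .
\]
The right side is nonzero by Proposition \ref{pencil}(2) and Lemma \ref{retract}(2), since $M\notin\bP$. So $M'\notin\bP$, as required.
\end{proof}

\begin{theorem}\label{strat}
For $M,M'\in\bK_\Omega$ the following hold.
\begin{enumerate}
\item $\Supp(M)=\{\bP:M\otimes E_\bP\ne0\}$, and $\Supp(\Gamma_\bP\unit)=\{\bP\}$.
\item $M\in\Loc(M')$ if and only if $\Supp(M)\subseteq\Supp(M')$.
\item $\Supp(M\otimes M')=\Supp(M)\cap\Supp(M')$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\theta(M)=\{\bP:M\otimes E_\bP\neq0\}$. By Lemma \ref{retract}, $\theta(M)=\{\bP:F_\bP M\ne0\}$ and $\theta$ satisfies (3).

We prove (2) for $\theta$. One direction is clear, so suppose that $\theta(M)\subseteq\theta(M')$. By Proposition \ref{generate}, $M$ lies in the localizing ideal generated by the objects $M\otimes E_\bQ\res$. Consider a nonzero one, and let $\bP$ be the prime over which $(\Omega',\bQ)$ lies. Then $M_{\Omega'}\otimes E_\bQ\neq0$, so $\bP\in\theta(M)\subseteq\theta(M')$ by Lemmas \ref{basechange} and \ref{retract}. The same lemmas give $E_\bQ\in\Loc(M'_{\Omega'})$. By \eqref{resloc}, $E_\bQ\res\in\Loc(M')$. Hence $M\in\Loc(M')$. In particular, $\theta(M)=\varnothing$ only for $M=0$.

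It remains to compare $\theta$ with $\Supp$. Let $V$ be specialization-closed. If $\bQ\notin V$, then $\Gamma_V\unit\otimes E_\bQ=0$, since $\Gamma_V\unit$ is built from objects of $\bQ$. If $\bQ\in V$, some compact $Z\notin\bQ$ annihilates $L_V\unit$, so $L_V\unit\otimes E_\bQ=0$ by Lemma \ref{retract}. Thus $\Gamma_\bP\unit\otimes E_\bQ$ is $E_\bP$ for $\bQ=\bP$, and is zero otherwise. We get $\theta(\Gamma_\bP\unit\otimes M)=\{\bP\}\cap\theta(M)$. As $\theta$ detects zero, $\theta=\Supp$.
\end{proof}

\section{Descent from the Drinfeld center}\label{s-center}

From now on $\bC$ is an arbitrary finite tensor category over $\kk$. Its Drinfeld center $\bZ$ is a braided finite tensor category. The forgetful functor $\sU:\bZ\to\bC$ is exact and monoidal, and it preserves projectives \cite{EO,EGNO,Va}. Let $\sR$ be its right adjoint. By rigidity there is a projection formula $\sR(\sU Z\otimes M)\cong Z\otimes\sR M$.

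The object $\sU\sR M$ is the end $\int_XX\otimes M\otimes X^*$. It is the image of a fixed object of $\bC\boxtimes\bC$ under the exact functor $A\boxtimes B\mapsto A\otimes M\otimes B$; see \cite{Sh}. So $\sU\sR M$ has a finite filtration, natural in $M$, with factors $S\otimes M\otimes S'$ for simple objects $S$ and $S'$. In particular $\sR$ is exact. It preserves injectives because $\sU$ is exact.

All of this extends to ind-objects, and so descends to the big stable categories. There we have
\begin{equation}\label{UR}
\sU\sR M\in\Loc(M).
\end{equation}

For $\bP\in\Spc\ul{\bZ}$, put $g_\bP=\sU(\Gamma_\bP\unit)$. This object tensor-commutes with every object of $\ul{\Ind(\bC)}$. Define
\[
\tau(M)=\{\bP\in\Spc\ul{\bZ}:g_\bP\otimes M\ne0\},\qquad Y=\tau(\unit).
\]
The object $G$ is a self-dual generator. So if $M\neq0$, then $\Hom^*(\unit,M\otimes G)\ne0$, and hence $\sR(M\otimes G)\ne0$. The projection formula and Theorem \ref{strat}(3) now give
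\begin{equation}\label{tau}
\tau(M)=\Supp\sR(M\otimes G),\qquad\tau(\sU Z\otimes M)=\Supp(Z)\cap\tau(M).
\end{equation}
In particular $\tau(M)$ is closed for compact $M$, and $Y$ is closed.

\begin{theorem}\label{descent}
There is a homeomorphism $Y\cong\Spc\ul{\bC}$ which identifies $\tau$ with $\Supp$. For $M,M'\in\ul{\Ind(\bC)}$ we have
\begin{enumerate}
\item $\Loc(M)=\Loc(g_\bP:\bP\in\tau(M))$;
\item $\tau(M\otimes G\otimes M')=\tau(M)\cap\tau(M')$.
\end{enumerate}
Consequently Theorem \ref{mainA} holds.
\end{theorem}

\begin{proof}
(1) The objects $Z$ for which $\sU Z\otimes M$ lies in the right side form a localizing ideal of $\ul{\Ind(\bZ)}$. It contains every $\Gamma_\bP\unit$, so it contains $\unit$ by Theorem \ref{strat}. Thus $M$ lies in the right side. Conversely, let $\bP\in\tau(M)$. By \eqref{tau} and Theorem \ref{strat}, $\Gamma_\bP\unit\in\Loc(\sR(M\otimes G))$. Applying $\sU$ and using \eqref{UR}, we get $g_\bP\in\Loc(M)$.

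(2) The inclusion $\subseteq$ holds because $g_\bP$ commutes with all objects. Let $\bP\in\tau(M)\cap\tau(M')$. Since $G$ generates, the objects $N$ with $g_\bP\otimes M\otimes G\otimes N=0$ form a two-sided localizing ideal. If it contained $M'$, it would contain $g_\bP$ by (1). As $g_\bP\otimes g_\bP\cong g_\bP$ and $\unit$ is a summand of $G$, this would force $g_\bP\otimes M=0$, a contradiction.

The restriction of $\tau$ to $\ul{\bC}$ is a support datum with values in $Y$, which is sober, and Noetherian by Theorem \ref{noeth}. It is realizing by \eqref{tau} and Theorem \ref{noeth}. The map $\tau$ is an extension of it, faithful by (1) and tensorial by (2). Theorem \ref{recognition} gives the first assertion.

By (1), each localizing ideal is generated by the objects $g_\bP$ which it contains. Moreover $\tau(g_\bP)=\{\bP\}$ for $\bP\in Y$. So $S\mapsto\{M:\tau(M)\subseteq S\}$ is a bijection from subsets of $Y$ to localizing ideals. Finally, a thick ideal $\mathbf I$ of $\ul{\bC}$ consists of the compact objects of $\Loc(\mathbf I)$ \cite[Lemma 2.2]{Ne}. Since every closed set is realized, the thick ideals correspond to the specialization-closed subsets.
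\end{proof}

\section{Applications to support varieties}\label{s-appl}

Our applications rest on a Nullstellensatz: if one compact object is not in the ideal generated by another, then a compact object witnesses this.

\begin{proposition}\label{nullstellensatz}
Let $M,M'\in\ul{\bC}$ with $M\notin\langle M'\rangle$. There is a nonzero $N\in\langle M\rangle$ such that $N\otimes B\otimes M'=0$ for all $B\in\ul{\bC}$.
\end{proposition}

\begin{proof}
By Theorem \ref{descent}, $\tau(M)\not\subseteq\tau(M')$. Apply Theorem \ref{noeth} to $\bZ$. By \eqref{tau}, the locally closed subset $\mc V(\sR(M\otimes G))\setminus\mc V(\sR(M'\otimes G))$ of $\mc X_\kk$ is nonempty. So it has a $\kk$-point $z$. The support of $N_z\in\ul{\bZ}$ meets $\tau(M)$ and is disjoint from $\tau(M')$. By \eqref{tau}, $\sU N_z\otimes M\neq0$ and $\sU N_z\otimes M'=0$. Take $N=\sU N_z\otimes M$.
\end{proof}

\begin{theorem}\label{classifying}
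Let $(X,\sigma)$ be a faithful tensorial support datum on $\ul{\bC}$. Then $\sigma(M)\subseteq\sigma(M')$ if and only if $M\in\langle M'\rangle$. In particular, $\eta^{-1}$ is injective on closed subsets of $\Spc\ul{\bC}$. If $\sigma$ is realizing and $X$ is sober, then $\eta$ is a homeomorphism and $\eta^{-1}\Supp$ is a faithful tensorial extension of $\sigma$.
\end{theorem}

\begin{proof}
Suppose that $M\notin\langle M'\rangle$, and let $N$ be as in Proposition \ref{nullstellensatz}. The set $\sigma(N)$ is contained in $\sigma(M)$. It is nonempty by faithfulness, and it is disjoint from $\sigma(M')$ by tensoriality. So $\sigma(M)\not\subseteq\sigma(M')$. This proves the first claim. The second follows because every closed subset of $\Spc\ul{\bC}$ is a support.

If $\sigma$ is realizing, then $\eta^{-1}$ is an isomorphism between the lattices of closed sets. A continuous map of sober spaces with this property is a homeomorphism. The last claim then follows from Theorem \ref{mainA}.
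\end{proof}

We turn to the central cohomological support of \cite{NVY2}. The \emph{categorical center} $C^\bullet$ is the subalgebra of $\Ext^\bullet_\bC(\unit,\unit)$ generated by the homogeneous classes whose left and right actions on every simple object agree. The category $\bC$ satisfies \emph{weak finite generation} if $\bigoplus_{i\geq0}\Hom_{\ul{\bC}}(M,\Sigma^iM)$ is a finitely generated $C^\bullet$-module for each $M$. The annihilator of this module defines the closed set $\suppC(M)\subseteq\Proj C^\bullet$. Under weak finite generation, the following facts are known; see \cite{NVY2} and \cite[\S8]{CV}.

\begin{enumerate}
\item[(C1)] The support datum $\suppC$ is faithful. There is a continuous surjection $\rho:\Spc\ul{\bC}\to\Proj C^\bullet$ such that a homogeneous $g$ lies in $\rho(\bP)$ exactly when $\cone(g)\notin\bP$.
\item[(C2)] If $\suppC$ is tensorial, then $\rho\eta=\mathrm{id}$.
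\item[(C3)] If $C^\bullet$ is finitely generated, then $\rho(\supp M)=\suppC(M)$ for all $M$.
\end{enumerate}

\begin{theorem}\label{central}
Suppose that $\bC$ satisfies weak finite generation. If $\suppC$ is tensorial, then $\rho$ and $\eta$ are inverse homeomorphisms, and $\rho\Supp$ is a faithful tensorial extension of $\suppC$ which classifies the localizing ideals of $\ul{\Ind(\bC)}$. Conversely, if $C^\bullet$ is finitely generated and $\rho$ is injective, then $\suppC$ is tensorial.
\end{theorem}

\begin{proof}
Suppose that $\suppC$ is tensorial, and let $V\subseteq\Spc\ul{\bC}$ be closed. By (C2), the closed sets $V$ and $(\eta\rho)^{-1}(V)$ have the same preimage under $\eta$. By Theorem \ref{classifying} they are equal. Since the spectrum is $T_0$, we get $\eta\rho=\mathrm{id}$. The claims about $\rho\Supp$ follow from Theorem \ref{mainA}. The converse follows from (C3) and the tensoriality of $\supp$.
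\end{proof}

It is enough to check the tensor product property in the center. This links the conjecture to the tensor product property for braided finite tensor categories, which is studied in \cite{BPW}.

\begin{corollary}
Suppose that $\bC$ and $\bZ$ satisfy weak finite generation, and that the categorical center of $\bC$ is finitely generated. If the cohomological support of $\bZ$ satisfies $\suppC(Z\otimes Z')=\suppC(Z)\cap\suppC(Z')$ for all $Z,Z'\in\bZ$, then $\rho:\Spc\ul{\bC}\to\Proj C^\bullet$ is a homeomorphism.
\end{corollary}

\begin{proof}
By Theorem \ref{central} for $\bZ$, any two distinct points of $Y$ are distinguished by $\supp(\cone(g))$ for some homogeneous class $g\in\Ext^\bullet_\bZ(\unit,\unit)$, which we may take of even degree. By naturality of half-braidings, $\sU g$ lies in the categorical center of $\bC$. By \eqref{tau}, $\tau(\cone(\sU g))=\supp(\cone(g))\cap Y$. So $\rho$ is injective by (C1) and Theorem \ref{descent}. Now apply both parts of Theorem \ref{central} to $\bC$.
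\end{proof}

\end{document}
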